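\documentclass[11pt]{amsart}
\usepackage[hmargin=3.1cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{state}{Theorem}
\renewcommand{\thestate}{\Alph{state}}
\swapnumbers
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{para}[lem]{}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Xc}{\mathscr{X}}
\newcommand{\ai}{\mathfrak{a}}
\newcommand{\bi}{\mathfrak{b}}
\newcommand{\ci}{\mathfrak{c}}
\newcommand{\di}{\mathfrak{d}}
\newcommand{\ei}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
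\newcommand{\mi}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\qi}{\mathfrak{q}}
\newcommand{\ri}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\sym}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\half}{\tfrac12}

\title[Non-vanishing of $r$-th order twists]{On the non-vanishing of central values of $r$-th order twists of Hecke $L$-functions over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field, let $\psi$ be a unitary Hecke character of $F$, and let $r\ge 3$. We prove that the number of Hecke characters $\chi$ of order $r$, with conductor of norm at most $X$, for which $L(\frac12,\psi\chi)\ne0$ is $X^{1+o(1)}$. The exponent is best possible, and $F$ need not contain the $r$-th roots of unity. For cubic Dirichlet characters this replaces the exponent $6/7$ of Baier and Young by $1$. The main new ingredient is a second moment bound of almost Lindel\"of strength, valid for an arbitrary family of products of many characters of prime conductor.
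\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of results}
We determine, on the logarithmic scale, how many twists of a given Hecke $L$-function by characters of a given order $r\ge3$ are nonzero at the central point. The result is unconditional and holds over every number field.

The methods that work when the base field contains the $r$-th roots of unity rest on a symmetry between the character and its argument, provided by the reciprocity law. Over other fields, for instance over $\Q$, this symmetry is lost. We replace it by a multiplicative structure on the family: we average over products of a large, fixed number of characters of prime conductor.

\begin{para}
Let $F$ be a number field. All Hecke characters in this paper are unitary, and $q(\chi)$ denotes the absolute norm of the conductor of $\chi$. Our main result is the following.

\begin{state}\label{thm:A}
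Let $\psi$ be a Hecke character of $F$ and let $r\ge3$. For every $\eps>0$ and all sufficiently large $X$, we have
\[
X^{1-\eps}\le \#\big\{\chi \text{ of exact order } r:\ q(\chi)\le X,\ L(\half,\psi\chi)\ne0\big\}\le X^{1+\eps}.
\]
The lower bound remains true if we count only those $\chi$ that are trivial at a prescribed finite set of places, have square-free conductor, and have order exactly $r$ on the local units at each prime dividing the conductor.
\end{state}

The upper bound is just a bound for the number of all characters of order $r$. Since $\psi$ may be multiplied by $|\cdot|^{it}$, the theorem also applies at every point of the critical line. We single out two special cases.
\end{para}

\begin{cor}\label{cor:main}
\emph{(a)} For every $r\ge3$, there are $X^{1+o(1)}$ primitive Dirichlet characters $\chi$ of order $r$ and conductor at most $X$ such that $L(\half,\chi)\ne0$.

\emph{(b)} Every number field $F$ has $X^{1/2+o(1)}$ cyclic cubic extensions $E$, with relative discriminant of norm at most $X$, such that $\zeta_E(s)/\zeta_F(s)$ does not vanish at $s=\half$.
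\end{cor}

\begin{para}
Theorem~\ref{thm:A} follows from two moment estimates. The first of them makes no assumption on the order or on the origin of the characters.

\begin{state}\label{thm:B}
Let $\psi$ be a Hecke character of $F$, let $k,\nu\ge1$ be integers, and let $P\ge2$. Let $\Xc$ be a set of Hecke characters of finite order whose conductors are prime ideals of norm at most $P$, not dividing the conductor of $\psi$. Assume that no prime is the conductor of more than $\nu$ elements of $\Xc$. Then
\[
\sideset{}{^*}\sum_{\xi_1,\dots,\xi_k\in\Xc}\big|L(\half,\psi\xi_1\cdots\xi_k)\big|^2\ll_{F,\psi,k,\nu,\eps}P^{k+2+\eps},
\]
where the star restricts the sum to tuples with pairwise distinct conductors.
\end{state}

Put $X=P^k$. The family has $O(X)$ members, of conductor $O(X)$, and the bound is $X^{1+2/k+\eps}$. It therefore approaches the bound $X^{1+\eps}$ given by the Lindel\"of hypothesis as $k$ grows. For comparison, the classical large sieve bound for the eighth moment gives $X^{5/4+\eps}$ for an arbitrary set of $X$ primitive Dirichlet characters of conductor at most $X$.
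\end{para}

\begin{para}
The second estimate is an asymptotic formula for a first moment. Let $S$ be a sufficiently large finite set of primes of $F$. In \S\ref{sec:chars} we attach a character $\chi_a$ of $F$ of order $r$ to certain principal ideals $a$ of $F(\mu_r)$. In \S\ref{sec:family} we define a set $\Fc(k,P)$ of such ideals. Each of them is a product of $k$ primes of norm $\asymp P$, and $\#\Fc(k,P)\asymp(P/\log P)^k$.

\begin{state}\label{thm:C}
Let $\psi$ and $r$ be as in Theorem~\ref{thm:A}, and put $n=[F(\mu_r):F]$. If $k$ is a sufficiently large multiple of $48nr$, then as $P\to\infty$ we have
\[
\frac1{\#\Fc(k,P)}\sum_{a\in\Fc(k,P)}L(\half,\psi\chi_a)=C_\psi+O\Big(\frac1{\log P}\Big),
\]
where
\[
C_\psi=\prod_{\pp\in S}\big(1-\psi(\pp)|\pp|^{-1/2}\big)^{-1}\prod_{\pp\notin S}\big(1-\psi(\pp)^r|\pp|^{-r/2}\big)^{-1}\ne0 .
\]
\end{state}
\end{para}

\begin{rem}
We do not obtain a positive proportion of non-vanishing. The family $\Fc(k,P)$ has density zero, and Theorem~\ref{thm:B} is an upper bound that leaves no room for a mollifier. Theorem~\ref{thm:C} uses the Siegel--Walfisz theorem, so our constants are not effective in general.
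\end{rem}

\subsection{Prior and related developments}
It is expected that $L(\half,\chi)\ne0$ for every primitive Dirichlet character. For quadratic characters this is Chowla's conjecture \cite{Cho65}, and Soundararajan \cite{S00} proved non-vanishing for at least $7/8$ of a natural quadratic family. For $r\ge3$, what is known depends strongly on whether $F$ contains the group $\mu_r$ of $r$-th roots of unity.

When $\mu_r\subset F$, first moments were studied by Friedberg, Hoffstein and Lieman \cite{FHL03} and by Luo \cite{Luo04}. Blomer, Goldmakher and Louvel \cite{BGL14} proved a large sieve inequality and a non-vanishing theorem for every $r$, and de Faveri \cite{dF26} has recently sharpened their inequality. Positive proportions of non-vanishing are now known in cubic and quartic families \cite{DFDS24,CFD26}, and in the square-free family for every $r\ge3$ when $\mu_{2r}\subset F$ \cite{DIPP26}. Where they apply, these positive-proportion results are stronger than Theorem~\ref{thm:A}.

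Much less is available when $\mu_r\not\subset F$. The closest earlier work is that of Baier and Young \cite{BY10}. They evaluated the first moment of cubic Dirichlet $L$-functions, bounded the second moment by $X^{6/5+\eps}$, and showed that $\gg X^{6/7-\eps}$ of the central values are nonzero. Gao and Zhao \cite{GZ21,GZ23} studied first moments over $\Q$ for the orders $3$, $4$ and $6$, in part under the Lindel\"of hypothesis. Under the Generalized Riemann Hypothesis, they obtained a positive proportion of non-vanishing for the orders $3$ and $4$ \cite{GZ22}, and Hong \cite{Ho26a} found a secondary term in the cubic first moment. For analogues over function fields, see \cite{DFL21,Ho26b}.

The orders $3$, $4$ and $6$ are those for which $\Q(\mu_r)$ is a quadratic field. For other composite orders one can sometimes fix a character and vary a twist of smaller order. This device is not available for prime $r$, and it does not produce the characters in the last sentence of Theorem~\ref{thm:A}.

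\subsection{The overall strategy of the proof}
For Theorem~\ref{thm:B}, we must bound the mean square of a Dirichlet polynomial of length about $P^j$ over products of $2j$ characters. If $\Xc$ is closed under conjugation, the kernel of this mean square is an even power of a real function. By positivity, arbitrary bounded coefficients may then be replaced by a smooth weight. For a length slightly larger than $P^j$, the functional equation turns the smooth sum into a shorter one. We then absorb two of the characters into the coefficients and repeat with $j-1$ in place of $j$. At each step the degenerate products contribute a term of relative size $P^2$. These terms are added, not multiplied, so the total loss does not grow with $j$.

The combination of positivity and reflection comes from the work of Jutila \cite{Jut77} and Heath-Brown \cite{HB79} on double zeta sums. A recursion of a similar kind underlies the quadratic large sieve \cite{HB95}. What we add is the observation that, for a product family, the recursion stays within families of the same type and can be run to the end.

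For Theorem~\ref{thm:C}, we use a very unbalanced approximate functional equation. Its first sum has length $X^{1-\delta}$ and its dual sum has length $X^{\delta}$, where $X=P^k$. The average of $\chi_a(\nn)$ over the family is a product of $k$ averages. Two groups of these factors bring the first sum to the edge of a saving, by the P\'olya--Vinogradov inequality. A third group supplies the saving. In the dual sum, any fixed power saving in the average of the root numbers is then enough, and we get one from a bilinear estimate.

Factorable moduli were used for non-vanishing problems by Luo \cite{Luo05} and by Radziwi\l\l\ and Yang \cite{RY23}, and for cubic characters by Ghosh and Mitra \cite{GM26}. Cancellation of root numbers in the dual sum is also used in \cite{BY10}. The bilinear treatment of Gauss sums goes back to Heath-Brown and Patterson \cite{HBP79}.

\section{Notation and definitions}

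\subsection{Notation related to ideals}
Ideals are nonzero and integral unless we say otherwise. We write $|\ai|$ for the absolute norm of an ideal of any number field, and $\#I$ for the cardinality of a finite set $I$. We often use that a fixed number field has $O(x)$ ideals of norm at most $x$.

The letter $\eps$ denotes a small positive number, not necessarily the same at each occurrence. Implied constants may depend on $\eps$, on the fixed data $F,\psi,r,S$, and on fixed parameters such as $h,j,k,\nu,B$. They never depend on $P$, on the set $\Xc$, or on bounded coefficients.

\subsection{Hecke $L$-functions}

\begin{para}
A Hecke character $\vartheta$ is a unitary character of the id\`ele class group. Its conductor is denoted by $\ff(\vartheta)$, so that $q(\vartheta)=|\ff(\vartheta)|$. We also regard $\vartheta$ as a completely multiplicative function on ideals, vanishing exactly at the ideals that are not coprime to $\ff(\vartheta)$. If $\alpha$ and $\beta$ have coprime conductors, then $(\alpha\beta)(\nn)=\alpha(\nn)\beta(\nn)$ for all $\nn$. By contrast, a \emph{ray class character modulo $\qi$} need not be primitive, and vanishes at all ideals not coprime to $\qi$.
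\end{para}

\begin{para}
Suppose that $\vartheta$ is not of the form $|\cdot|^{it}$. Then $L(s,\vartheta)$ is entire, of polynomial growth in vertical strips, and
\begin{equation}\label{eq:FE}
L(s,\vartheta)=W(\vartheta)\,q(\vartheta)^{1/2-s}g_\vartheta(s)L(1-s,\ov\vartheta),\qquad |W(\vartheta)|=1 .
\end{equation}
Here $g_\vartheta(s)=|D_F|^{1/2-s}L_\infty(1-s,\ov\vartheta)/L_\infty(s,\vartheta)$ depends only on $F$ and on the archimedean component of $\vartheta$. It is holomorphic for $\Re(s)<1$, with polynomial growth in closed vertical strips contained in that half-plane. In our applications the archimedean component ranges over a finite set.

If $\alpha$ and $\beta$ have coprime conductors and $\beta$ is trivial at the archimedean places, then
\begin{equation}\label{eq:Wmult}
W(\alpha\beta)=W(\alpha)W(\beta)\,\alpha(\ff(\beta))\,\beta(\ff(\alpha)).
\end{equation}
This is the product over all finite places of the formula for an unramified twist of a local epsilon factor \cite[\S3]{Ta79}.
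\end{para}

\begin{para}
For $y>0$, put
\[
V(y)=\frac1{2\pi i}\int_{(2)}y^{-u}e^{u^2}\,\frac{du}{u}.
\]
Then $V(y)=1+O(y)$ and $V(y)\ll_B(1+y)^{-B}$ for every $B\ge1$. Let $A>0$. We integrate $L(\half+u,\vartheta)A^ue^{u^2}/u$ over the line $\Re(u)=2$, move the line to $\Re(u)=-B$, and apply \eqref{eq:FE}. This gives
\begin{multline}\label{eq:AFE}
L(\half,\vartheta)=\sum_{\nn}\frac{\vartheta(\nn)}{|\nn|^{1/2}}V\Big(\frac{|\nn|}{A}\Big)\\
-\frac{W(\vartheta)}{2\pi i}\int_{(-B)}\Big(\frac{A}{q(\vartheta)}\Big)^{u}g_\vartheta(\half+u)\sum_{\nn}\frac{\ov\vartheta(\nn)}{|\nn|^{1/2-u}}\;e^{u^2}\frac{du}u .
\end{multline}
\end{para}

\subsection{Character sums}
We need three standard estimates. The first is a smoothed P\'olya--Vinogradov inequality.

\begin{lem}\label{lem:PV}
Let $\theta$ be a nonprincipal ray class character of a fixed number field, modulo an ideal of norm $q$. For $Y\ge1$, we have
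\[
\sum_\nn\theta(\nn)e^{-|\nn|/Y}\ll q^{1/2}(qY)^\eps .
\]
\end{lem}

\begin{proof}
The sum equals $\frac1{2\pi i}\int_{(2)}L(s,\theta)\Gamma(s)Y^s\,ds$. Move the line to $\Re(s)=\eps$. On that line, the convexity bound \cite[\S5.2]{IK} gives $L(s,\theta)\ll q^{1/2+\eps}(1+|s|)^{O(1)}$. The Euler factors missing from an imprimitive $L$-function contribute $O(q^\eps)$.
\end{proof}

The second is the reflection principle.

\begin{lem}\label{lem:reflect}
Fix $w\in C_c^\infty(0,\infty)$ and $h\ge1$. Let $P\ge2$, and let $\theta\ne1$ be a Hecke character of $F$ of finite order with $q(\theta)\le P^h$. If $Y\ge1$ and $Z\ge Pq(\theta)/Y$, then
\[
\frac1Y\Big|\sum_\nn\theta(\nn)w\Big(\frac{|\nn|}Y\Big)\Big|^2\ll1+\int_\R\Big|\sum_{|\nn|\le Z}\frac{\theta(\nn)}{|\nn|^{1/2+it}}\Big|^2\frac{dt}{1+t^2}.
\]
\end{lem}

\begin{proof}
Put $q=q(\theta)$. The Mellin transform $\widehat w$ of $w$ is entire and decays rapidly in vertical strips. By Mellin inversion and \eqref{eq:FE}, the sum on the left equals
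\[
\frac{W(\theta)}{2\pi i}\int_{(-h)}\widehat w(s)\,Y^sq^{1/2-s}g_\theta(s)\sum_\nn\frac{\ov\theta(\nn)}{|\nn|^{1-s}}\,ds .
\]
The terms with $|\nn|>Z$ contribute $\ll q^{1/2}(q/YZ)^h\le q^{1/2}P^{-h}\le1$. For the remaining finite sum, move the line to $\Re(s)=\half$, where $|Y^sq^{1/2-s}|=Y^{1/2}$. Now conjugate that sum and apply the Cauchy--Schwarz inequality to the integral.
\end{proof}

\begin{para}\label{par:SW}
The third is the Siegel--Walfisz theorem for number fields \cite{Mit56}. Fix a number field and a constant $D>0$. Then there is $c>0$ such that
\[
\sum_{|\PP|\le x}\eta(\PP)\ll x\exp\big(-c\sqrt{\log x}\big),
\]
uniformly over nonprincipal ray class characters $\eta$ whose modulus has norm at most $(\log x)^D$. The sum is over prime ideals.
\end{para}

\section{The second moment over product families}

\begingroup
\renewcommand{\thelem}{\thesubsection.\arabic{lem}}

In this section we prove Theorem~\ref{thm:B}. Throughout, $\Xc$ is a set of Hecke characters of $F$ of finite order whose conductors are primes of norm at most $P$, each prime occurring at most $\nu$ times. In particular $\#\Xc\ll P$.

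\subsection{Mean values of Dirichlet polynomials}

\begin{prop}\label{prop:mean}
Let $j\ge0$ and $k\ge2j$ be integers. For all complex numbers $c_\nn$ with $|c_\nn|\le1$, we have
\[
\sum_{\xi_1,\dots,\xi_k\in\Xc}\Big|\sum_{|\nn|\le P^{j+2}}\frac{c_\nn\,\xi_1(\nn)\cdots\xi_k(\nn)}{|\nn|^{1/2}}\Big|^2\ll P^{k+2+\eps}.
\]
\end{prop}

Note that the conductors of the $\xi_i$ are not required to be distinct here.

\begin{proof}
After enlarging $\Xc$ and doubling $\nu$, we may assume that $\Xc$ is closed under complex conjugation. We argue by induction on $j$. For a given $j$ it is enough to treat $k=2j$, because we can fix $\xi_{2j+1},\dots,\xi_k$ in $O(P^{k-2j})$ ways and absorb them into $c_\nn$. The case $j=0$ follows from $\sum_{|\nn|\le P^2}|\nn|^{-1/2}\ll P$.

Let $j\ge1$ and $k=2j$. The terms with $|\nn|\le P^{j+1}$ are covered by the case $j-1$. We split the other terms into $O(\log P)$ blocks $M<|\nn|\le2M$, where
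\begin{equation}\label{eq:Mrange}
P^{j+1}\le M\le P^{j+2}.
\end{equation}
It suffices to bound the mean square of a single block by $O(P^{2j+2+\eps})$.

\smallskip
\textbf{Step 1: Positivity.}
Put $\Delta(\mi,\nn)=\sum_{\xi\in\Xc}\xi(\mi)\ov\xi(\nn)$. This is a real number, since $\Xc$ is closed under conjugation. Hence $\Delta(\mi,\nn)^{2j}\ge0$. Fix a nonnegative $w\in C_c^\infty(0,\infty)$ with $w\ge1$ on $[1,2]$. The mean square of the block is
\[
\sum_{M<|\mi|,|\nn|\le2M}\frac{c_\mi\ov{c_\nn}}{|\mi\nn|^{1/2}}\Delta(\mi,\nn)^{2j}
\le\frac1M\sum_{\mi,\nn}w\Big(\frac{|\mi|}M\Big)w\Big(\frac{|\nn|}M\Big)\Delta(\mi,\nn)^{2j}
=\sum_{\boldsymbol\xi\in\Xc^{2j}}U(\boldsymbol\xi),
\]
where
\[
U(\boldsymbol\xi)=\frac1M\Big|\sum_\nn\xi_1(\nn)\cdots\xi_{2j}(\nn)\,w\Big(\frac{|\nn|}M\Big)\Big|^2 .
\]

\smallskip
\textbf{Step 2: Degenerate tuples.}
Given $\boldsymbol\xi$, let $I$ be the set of indices $i$ such that $\ff(\xi_i)\ne\ff(\xi_{i'})$ for all $i'\ne i$. If $I$ is empty, then at most $j$ distinct primes occur as conductors, so there are $O(P^j)$ such tuples. Each satisfies $U(\boldsymbol\xi)\ll M$. By \eqref{eq:Mrange}, their total contribution is $O(P^{2j+2})$.

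\smallskip
\textbf{Step 3: Reflection.}
Now fix a nonempty set $I$, and put $f=2j-\#I$. Fix also the characters $\xi_i$ with $i\notin I$; there are $O(P^f)$ choices for them. Each of their conductors occurs at least twice, so the product $\ri$ of their distinct conductors satisfies $|\ri|\le P^{f/2}$.

Let $\rho$ be the Hecke character $\prod_{i\notin I}\xi_i$. Its conductor divides $\ri$, and we put $\ri'=\ri/\ff(\rho)$. Let $\theta=\rho\prod_{i\in I}\xi_i$. This character has conductor $\ff(\rho)\prod_{i\in I}\ff(\xi_i)$, so it is nontrivial. For all $\nn$ we have
\[
\theta(\nn)=\rho(\nn)\prod_{i\in I}\xi_i(\nn),\qquad
\xi_1(\nn)\cdots\xi_{2j}(\nn)=\theta(\nn)\,\mathbf 1_{(\nn,\ri')=1}.
\]
By M\"obius inversion, the sum over $\nn$ in $U(\boldsymbol\xi)$ equals
\[
\sum_{\di\mid\ri'}\mu(\di)\theta(\di)\sum_\nn\theta(\nn)\,w\Big(\frac{|\nn|}{Y_\di}\Big),\qquad Y_\di=\frac M{|\di|}.
\]
There are at most $2^j$ divisors $\di$. By \eqref{eq:Mrange}, we have $1\le Y_\di\le M$ and
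\[
\frac{Pq(\theta)}{Y_\di}\le\frac{P\cdot P^{2j-f}\,|\ri|}{M}\le P^{j-f/2}.
\]
Put $j'=\min\big(j-1,\lfloor\#I/2\rfloor\big)$. Since $\#I/2=j-f/2$, we have
\[
0\le j'<j,\qquad \#I\ge2j',\qquad j-f/2\le j'+2 .
\]
We may therefore apply Lemma~\ref{lem:reflect} with $h=2j$ and $Z=P^{j'+2}$. It gives
\begin{equation}\label{eq:Ubound}
U(\boldsymbol\xi)\ll1+\int_\R\Big|\sum_{|\nn|\le P^{j'+2}}\frac{\rho(\nn)|\nn|^{-it}}{|\nn|^{1/2}}\prod_{i\in I}\xi_i(\nn)\Big|^2\frac{dt}{1+t^2}.
\end{equation}

\smallskip
\textbf{Step 4: Induction.}
The right-hand side of \eqref{eq:Ubound} is defined and nonnegative for every $(\xi_i)_{i\in I}\in\Xc^I$, whether or not the conductors are distinct. The coefficients $\rho(\nn)|\nn|^{-it}$ are bounded by $1$ and do not depend on these characters. We sum over all of $\Xc^I$ and apply the case $j'$ of the proposition, with $k=\#I$. The result is $O(P^{\#I+2+\eps})$. Multiplying by the $O(P^f)$ choices made in Step 3, and summing over the finitely many sets $I$, we obtain $O(P^{2j+2+\eps})$, as required.
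\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Put $j=\lfloor k/2\rfloor$, $A=P^{j+1}$ and $Z=P^{j+2}$. Let $\xi_1,\dots,\xi_k\in\Xc$ have distinct conductors, and put $\vartheta=\psi\xi_1\cdots\xi_k$. Then $\vartheta$ is ramified, $q(\vartheta)\ll P^{2j+1}$, and $\vartheta(\nn)=\psi(\nn)\xi_1(\nn)\cdots\xi_k(\nn)$ for all $\nn$.

Apply \eqref{eq:AFE} with $B=j+2$. In the first sum, the terms with $|\nn|>Z$ contribute $\ll Z^{1/2}(A/Z)^B\ll1$. In the integral, the terms with $|\nn|>Z$ contribute $\ll(q(\vartheta)/A)^BZ^{1/2-B}\ll1$. For the remaining terms of the integral, we move the line to $\Re(u)=-\eps$. We obtain
\[
|L(\half,\vartheta)|^2\ll1+\Big|\sum_{|\nn|\le Z}\frac{\vartheta(\nn)}{|\nn|^{1/2}}V\Big(\frac{|\nn|}A\Big)\Big|^2
+P^{2j\eps}\int_\R\Big|\sum_{|\nn|\le Z}\frac{\vartheta(\nn)}{|\nn|^{1/2+\eps+it}}\Big|^2\frac{dt}{1+t^2}.
\]
The coefficients $\psi(\nn)V(|\nn|/A)$ and $\psi(\nn)|\nn|^{-\eps-it}$ are bounded and independent of the $\xi_i$. Summing over the tuples and applying Proposition~\ref{prop:mean} proves the theorem. \qed

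\endgroup

\section{The $r$-th order characters and their root numbers}

From now on, $\psi$ and $r\ge3$ are fixed. We use the basic properties of the $r$-th power residue symbol as given in \cite[Exercises 1 and 2]{CF}.

\subsection{Character data}\label{sec:data}

\begin{para}
Let $K=F(\mu_r)$, $G=\operatorname{Gal}(K/F)$ and $n=[K:F]$. The field $K$ is totally imaginary. We fix an embedding of $\mu_r$ into $\C^\times$. For $\sigma\in G$, define $\kappa(\sigma)\in\{1,\dots,r-1\}$ by $\sigma\zeta=\zeta^{\kappa(\sigma)}$ for $\zeta\in\mu_r$.

Fix a finite set $S$ of primes of $F$ that contains the divisors of $r\ff(\psi)$, and such that the primes of $K$ above $S$ generate the class group of $K$. The extension $K/F$ is unramified at the primes outside $S$.

Let $\ci$ be an ideal of $K$ whose prime divisors are exactly the primes above $S$. We take its exponents so large that every $x\equiv1\pmod\ci$ is an $r$-th power in $K_v$ for all $v\mid\ci$. Let $\Ac$ be the set of ideals of $K$ that have a generator $a\equiv1\pmod\ci$.
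\end{para}

\begin{para}
Let $u\equiv1\pmod\ci$ be a unit of $K$. The abelian extension $K(u^{1/r})/K$ is unramified everywhere, and all primes above $S$ split completely in it. Since these primes generate the class group, the extension is trivial. Thus $u$ is an $r$-th power.

It follows that, for an ideal $\bi$ of $K$ coprime to $\ci$, the residue symbol $\big(\frac a\bi\big)$ depends only on the ideal $(a)\in\Ac$. As usual, it is zero when $a$ and $\bi$ are not coprime. We use the same letter for an element of $\Ac$ and for a generator congruent to $1$ modulo $\ci$.
\end{para}

\begin{para}\label{par:eta}
The map $(a)\mapsto\big(\frac a\bi\big)$ is trivial when $a\equiv1\pmod{\ci\bi}$. It therefore defines a character of the subgroup of the ray class group modulo $\ci\bi$ formed by the classes that are trivial modulo $\ci$. We choose an extension $\eta_\bi$ to the whole ray class group, so that
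\[
\eta_\bi(a)=\sym a\bi\qquad(a\in\Ac).
\]

Let $\bi\ne\bi'$ be $r$-th power-free and coprime to $\ci$. By the Chinese remainder theorem, there is $a\in\Ac$ coprime to $\bi\bi'$ with $\big(\frac a\bi\big)\ne\big(\frac a{\bi'}\big)$. Hence $\eta_\bi\ov{\eta_{\bi'}}$ is a nonprincipal character modulo $\ci\bi\bi'$. In the same way, if $\bi\ne\OO_K$ is $r$-th power-free, then $\eta_\bi\varphi$ is nonprincipal for every ray class character $\varphi$ modulo $\ci$.
\end{para}

\subsection{The characters $\chi_a$}\label{sec:chars}

\begin{para}
Let $\Pc$ be the set of prime ideals $\pi\in\Ac$ of residue degree one over $F$. The prime $\pp_\pi$ of $F$ below $\pi$ lies outside $S$, splits completely in $K$, and satisfies $|\pp_\pi|=|\pi|$.

By class field theory, the Kummer extension $K(\pi^{1/r})/K$ gives a Hecke character of $K$ of order $r$, with value $\big(\frac\pi\PP\big)$ at each prime $\PP\nmid\pi\ci$. This character is trivial at the archimedean places and at the places above $S$. It is ramified only at $\pi$, where the ramification is tame and the restriction to the local units has order exactly $r$.

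Let $\chi_\pi$ be its restriction to the id\`eles of $F$. The local component of $\chi_\pi$ at a place $v$ is the product of the restrictions to $F_v^\times$ of the components at the places above $v$. The completions of $F$ at $\pp_\pi$ and of $K$ at $\pi$ coincide. Hence $\chi_\pi$ has order $r$ and conductor $\pp_\pi$, and it has order exactly $r$ on the local units at $\pp_\pi$. It is trivial at the archimedean places and at the places in $S$.
\end{para}

\begin{para}
We call $a\in\Ac$ \emph{admissible} if $a=\pi_1\cdots\pi_l$ with $\pi_i\in\Pc$ and with the primes $\pp_{\pi_i}$ distinct. In that case we put $\chi_a=\chi_{\pi_1}\cdots\chi_{\pi_l}$. Its conductor is $\qi_a=\pp_{\pi_1}\cdots\pp_{\pi_l}$, and
\[
|\qi_a|=|a|,\qquad \qi_a\OO_K=\prod_{\sigma\in G}\sigma a .
\]
At most $n^l$ admissible ideals have a given value of $\qi_a$. Moreover,
\begin{equation}\label{eq:chia}
\chi_a(\pp)=1\quad(\pp\in S),\qquad
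\chi_a(\nn)=\sym a{\nn\OO_K}\quad(\nn\text{ coprime to }S).
\end{equation}
\end{para}

\subsection{Root numbers of products}
For admissible $a$, let $\bi_a$ be the $r$-th power-free part of the ideal
\[
\prod_{\sigma\in G}(\sigma^{-1}a)^{1+\kappa(\sigma)}.
\]

\begin{lem}\label{lem:root}
\emph{(a)} If $ab$ is admissible, then
\[
W(\psi\chi_{ab})=W(\psi\chi_a)\cdot W(\chi_b)\psi(\qi_b)\cdot\sym b{\bi_a}.
\]

\emph{(b)} We have $|\bi_a|\le|a|^{n(r-1)}$. On admissible ideals with $l$ prime factors, the map $a\mapsto\bi_a$ is at most $2^{nl}$-to-one.
\end{lem}

\begin{proof}
(a) Apply \eqref{eq:Wmult} with $\alpha=\psi\chi_a$ and $\beta=\chi_b$. Since $\ff(\psi)$ is supported on $S$, we have $\chi_b(\ff(\psi))=1$. It remains to show that $\chi_a(\qi_b)\chi_b(\qi_a)=\big(\frac b{\bi_a}\big)$.

By \eqref{eq:chia}, we have $\chi_b(\qi_a)=\prod_\sigma\big(\frac b{\sigma^{-1}a}\big)$. The element $a$ is a local $r$-th power at every place dividing $r\infty$, so the Hilbert symbols in the reciprocity law are trivial. Using also the Galois equivariance of the residue symbol, we find
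\[
\chi_a(\qi_b)=\prod_{\sigma\in G}\sym a{\sigma b}=\prod_{\sigma\in G}\sym{\sigma b}a=\prod_{\sigma\in G}\sym b{\sigma^{-1}a}^{\kappa(\sigma)}.
\]
Since $b$ is coprime to all conjugates of $a$, the exponents in the product of these two expressions may be reduced modulo $r$. This proves (a).

(b) The ideals $\sigma a$, for $\sigma\in G$, are square-free and pairwise coprime. This gives the bound on $|\bi_a|$ and shows that $\bi_a$ has at most $nl$ distinct prime divisors. Each prime dividing $a$ occurs in $\bi_a$ with exponent $1+\kappa(1)=2$, because $r\ge3$. Thus $a$ is a square-free divisor of $\bi_a$, and there are at most $2^{nl}$ of those.
\end{proof}

\subsection{A large sieve inequality}
We need only the following elementary inequality. In it, one variable is raised to a power until it is much longer than the other, a classical device for power residue symbols (compare \cite{Ell70}).

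\begin{lem}\label{lem:LS}
Let $h\ge1$ be an integer and let $Y\ge2$. For all complex numbers $c_a$ with $|c_a|\le1$, we have
\[
\sideset{}{^\flat}\sum_{|\bi|\le Y^{h/3}}\Big|\sum_{\substack{a\in\Ac\\|a|\le Y}}c_a\sym a\bi\Big|^{2h}\ll Y^{2h}(\log Y)^{h^2},
\]
where $\flat$ restricts the sum to $r$-th power-free ideals of $K$ coprime to $\ci$.
\end{lem}

\begin{proof}
Put $Z=Y^h$, and let $\tau_h$ be the $h$-fold divisor function on ideals of $K$. The $h$-th power of the inner sum has the form $\sum_{|\ai|\le Z}C_\ai\eta_\bi(\ai)$, with $C_\ai$ independent of $\bi$ and $|C_\ai|\le\tau_h(\ai)$. Since $\tau_h^2\le\tau_{h^2}$, we have $\sum|C_\ai|^2\ll Z(\log Z)^{h^2}$. By duality, it therefore suffices to prove that
\[
\sum_{|\ai|\le Z}\Big|\sideset{}{^\flat}\sum_{|\bi|\le Z^{1/3}}\lambda_\bi\eta_\bi(\ai)\Big|^2\ll Z\sum_\bi|\lambda_\bi|^2
\]
for all complex numbers $\lambda_\bi$.

Insert the weight $e^{1-|\ai|/Z}$, extend the sum to all $\ai$, and open the square. For $\bi=\bi'$, the sum over $\ai$ is $O(Z)$. For $\bi\ne\bi'$, the character $\eta_\bi\ov{\eta_{\bi'}}$ is nonprincipal by \S\ref{par:eta}, and its modulus has norm $O(Z^{2/3})$. The sum over $\ai$ is then $O(Z^{1/3+\eps})$, by Lemma~\ref{lem:PV}. There are $O(Z^{1/3})$ ideals $\bi'$ for each $\bi$, so these terms contribute $O(Z^{2/3+\eps}\sum|\lambda_\bi|^2)$.
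\end{proof}

\section{The first moment}

\subsection{The family}\label{sec:family}

\begin{para}
We fix the integers
\begin{equation}\label{eq:param}
h_0=3nr,\qquad m=8h_0,\qquad h_1=3mn,\qquad k=m\ell,
\end{equation}
where $\ell$ is an even integer with $\ell\ge216\,nh_1$. Every sufficiently large multiple $k$ of $2m=48nr$ is of this form. Note that $h_0$ and $h_1$ do not depend on $\ell$. We take $P$ large in terms of all these data.

For $1\le i\le k$, let
\[
\Pc_i=\{\pi\in\Pc:\ 2^{-i}P<|\pi|\le2^{1-i}P\}.
\]
Only $O(P^{1/2})$ primes of $K$ of norm at most $P$ have residue degree greater than one over $F$. Hence $\#\Pc_i\asymp P/\log P$, by the prime ideal theorem for ray classes.

For $I\subset\{1,\dots,k\}$, let $\Fc_I$ be the set of products $\prod_{i\in I}\pi_i$ with $\pi_i\in\Pc_i$. The factors have distinct norms, so these products are admissible. They have norm at most $P^{\#I}$, and $\#\Fc_I\asymp(P/\log P)^{\#I}$. We put
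\[
\Fc=\Fc(k,P)=\Fc_{\{1,\dots,k\}}.
\]
\end{para}

\begin{para}
For an ideal $\nn$ of $F$, define
\[
T_I(\nn)=\frac1{\#\Fc_I}\sum_{a\in\Fc_I}\chi_a(\nn),\qquad T(\nn)=T_{\{1,\dots,k\}}(\nn).
\]
Then $|T_I(\nn)|\le1$, and $T_{I\cup I'}=T_IT_{I'}$ whenever $I$ and $I'$ are disjoint.

Let $\Ec$ be the set of ideals of $F$ whose valuation at every prime outside $S$ is divisible by $r$. Summing over the part supported on $S$, we see that
\begin{equation}\label{eq:Ecount}
\#\{\ei\in\Ec:|\ei|\le x\}\ll x^{1/r}\le x^{1/3}\qquad(x\ge1).
\end{equation}
Every ideal $\nn$ is uniquely a product $\ei\mi$, with $\ei\in\Ec$ and with $\mi$ an $r$-th power-free ideal coprime to $S$. By \eqref{eq:chia},
\begin{equation}\label{eq:chin}
\chi_a(\ei\mi)=\mathbf 1_{(\ei,\qi_a)=1}\sym a{\mi\OO_K}.
\end{equation}
The ideal $\mi\OO_K$ has norm $|\mi|^n$ and determines $\mi$. It is $r$-th power-free, because $K/F$ is unramified at the primes outside $S$.
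\end{para}

\subsection{Two mean value estimates}

\begin{lem}\label{lem:T1}
Let $\#I=\ell$, let $h\ge1$ be an integer, and suppose that $1\le M\le P^{\ell h/(3n)}$. Then
\[
\sum_{|\nn|\le M}|T_I(\nn)|^{2h}\ll M^{1/3}(\log P)^{h^2+2h\ell}.
\]
\end{lem}

\begin{proof}
Write $\nn=\ei\mi$ and fix $\ei$. By \eqref{eq:chin}, we may apply Lemma~\ref{lem:LS} with $Y=P^\ell$ and $\bi=\mi\OO_K$, taking $c_a=\mathbf 1_{(\ei,\qi_a)=1}$ on $\Fc_I$ and $c_a=0$ elsewhere. It bounds the sum over $\mi$ by $O((\log P)^{h^2+2h\ell})$. Now sum over $\ei$ using \eqref{eq:Ecount}.
\end{proof}

\begin{lem}\label{lem:T2}
Let $\#I=j\ge1$ and $1\le M\le P^k$. Then
\[
\sum_{|\nn|\le M}|T_I(\nn)|^2\ll P^\eps\big(MP^{-j}+P^j\big).
\]
\end{lem}

\begin{proof}
The left-hand side is
\[
\ll\frac1{(\#\Fc_I)^2}\sum_{a,a'\in\Fc_I}\sum_\nn\chi_a(\nn)\ov{\chi_{a'}(\nn)}e^{-|\nn|/M}.
\]
For a given $a$, at most $n^j$ ideals $a'$ satisfy $\qi_{a'}=\qi_a$, and for these the inner sum is $O(M)$. For all other pairs, the function $\chi_a(\nn)\ov{\chi_{a'}(\nn)}$ is a nonprincipal ray class character modulo $\qi_a\qi_{a'}$. This modulus has norm at most $P^{2j}$, so the inner sum is $O(P^{j+\eps})$ by Lemma~\ref{lem:PV}.
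\end{proof}

\subsection{Averages of the characters}
The next proposition controls all terms of the first sum in \eqref{eq:AFE} that do not belong to the main term.

\begin{prop}\label{prop:offdiag}
Uniformly for $1\le M\le P^{k-\ell}$, we have
\[
\Sigma(M):=\frac1{M^{1/2}}\sum_{\substack{|\nn|\le M\\ \nn\notin\Ec}}|T(\nn)|\ll(\log P)^{-2}.
\]
\end{prop}

\begin{proof}
Put $D=6(2\ell+3)$. We consider three ranges of $M$.

\smallskip
\textbf{Case 1:} $M\le(\log P)^D$.
Let $\nn=\ei\mi\notin\Ec$ with $|\nn|\le M$, and put $\bi=\mi\OO_K$. Then $\bi\ne\OO_K$, and $\ei$ is too small to be divisible by any $\pp_\pi$ with $\pi\in\Pc_1$. By \eqref{eq:chin}, $T_{\{1\}}(\nn)$ is the average of $\eta_\bi(\pi)$ over $\pi\in\Pc_1$.

We restore the $O(P^{1/2})$ primes of residue degree greater than one, and detect the condition $\pi\in\Ac$ with the ray class characters $\varphi$ modulo $\ci$. Each $\eta_\bi\varphi$ is nonprincipal by \S\ref{par:eta}, and its modulus has norm $O((\log P)^{nD})$. By \S\ref{par:SW}, there is $c>0$ such that
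\[
|T(\nn)|\le|T_{\{1\}}(\nn)|\ll\exp\big(-c\sqrt{\log P}\big).
\]
Hence $\Sigma(M)\ll(\log P)^{D/2}\exp(-c\sqrt{\log P})$, which is enough.

\smallskip
\textbf{Case 2:} $(\log P)^D<M\le P^{\ell/(3n)}$.
Choose disjoint sets $J,J'\subset\{1,\dots,k\}$ of size $\ell$. Then $|T|\le|T_J||T_{J'}|$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:T1} with $h=1$ give
\[
\Sigma(M)\ll M^{-1/6}(\log P)^{1+2\ell}\le(\log P)^{-2}.
\]

\smallskip
\textbf{Case 3:} $P^{\ell/(3n)}<M\le P^{k-\ell}$.
Let $j$ be the least integer with $P^{2j}\ge M$. Since $k-\ell$ is even, we have $2j\le k-\ell$. We can therefore choose pairwise disjoint sets $I,I',J\subset\{1,\dots,k\}$ with $\#I=\#I'=j$ and $\#J=\ell$. Put
\[
\lambda=M^{-1/(24h_1)}.
\]
Our choice of $\ell$ gives $M>P^{72h_1}$, so $\lambda\le P^{-3}$.

By \eqref{eq:param}, we have $\ell h_1/(3n)=k$. Thus Lemma~\ref{lem:T1} applies with $h=h_1$, and it gives
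\[
\#\{\nn:\ |\nn|\le M,\ |T_J(\nn)|>\lambda\}\ll\lambda^{-2h_1}M^{1/3}(\log P)^{O(1)}=M^{5/12}(\log P)^{O(1)}.
\]
Since $|T|\le1$, these ideals contribute $\ll M^{-1/12}(\log P)^{O(1)}\ll P^{-1}$ to $\Sigma(M)$.

For all other ideals we have $|T|\le\lambda|T_I||T_{I'}|$. Note that $M^{1/2}\le P^j<PM^{1/2}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:T2}, they contribute
\[
\ll\lambda M^{-1/2}P^\eps\big(MP^{-j}+P^j\big)\ll\lambda P^{1+\eps}\ll P^{-1}.\qedhere
\]
\end{proof}

\subsection{Averages of the root numbers}

\begin{prop}\label{prop:dual}
Uniformly in the ideal $\nn$ of $F$ and in $u\in\C$ with $\Re(u)=-1$, we have
\[
\frac1{\#\Fc}\sum_{a\in\Fc}W(\psi\chi_a)\,\ov{\chi_a(\nn)}\,|a|^{-u}\ll P^{k-2\ell+\eps}.
\]
\end{prop}

\begin{proof}
Let $I=\{1,\dots,k/2\}$, let $I'$ be its complement, and put $Y=P^{k/2}$. Every element of $\Fc$ is uniquely a product $ab$ with $a\in\Fc_I$ and $b\in\Fc_{I'}$, and we have $|a|,|b|\le Y$. By Lemma~\ref{lem:root}(a), the average in the statement equals $Y^{-2u}\Omega$, where
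\[
\Omega=\frac1{\#\Fc_I\,\#\Fc_{I'}}\sum_{a\in\Fc_I}\sum_{b\in\Fc_{I'}}\alpha_a\beta_b\sym b{\bi_a}
\]
and
\[
\alpha_a=W(\psi\chi_a)\ov{\chi_a(\nn)}\Big(\frac{|a|}Y\Big)^{-u},\qquad
\beta_b=W(\chi_b)\psi(\qi_b)\ov{\chi_b(\nn)}\Big(\frac{|b|}Y\Big)^{-u}.
\]
These coefficients are bounded by $1$.

By Lemma~\ref{lem:root}(b), we have $|\bi_a|\le Y^{h_0/3}$, and each ideal occurs as $\bi_a$ for only $O(1)$ values of $a$. H\"older's inequality and Lemma~\ref{lem:LS} now give
\[
|\Omega|^{2h_0}\ll\frac1{\#\Fc_I\,(\#\Fc_{I'})^{2h_0}}\sideset{}{^\flat}\sum_{|\bi|\le Y^{h_0/3}}\Big|\sum_{b\in\Fc_{I'}}\beta_b\sym b\bi\Big|^{2h_0}\ll Y^{-1+\eps}.
\]
Hence $\Omega\ll P^{-k/(4h_0)+\eps}=P^{-2\ell+\eps}$. Finally, $|Y^{-2u}|=P^k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\begin{para}
For $a\in\Fc$, we apply \eqref{eq:AFE} to $\vartheta=\psi\chi_a$, with
\[
A=P^{k-\ell-1},\qquad B=1 .
\]
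We have $q(\vartheta)=q(\psi)|a|$. Also $g_\vartheta$ is independent of $a$, because $\chi_a$ is trivial at the archimedean places.

On the line $\Re(u)=-1$, the series over $\nn$ in the integral converges absolutely. We average over $a\in\Fc$ under the integral and the sum, and apply Proposition~\ref{prop:dual}. The integral then contributes
\[
\ll A^{-1}P^{k-2\ell+\eps}=P^{1-\ell+\eps}\ll P^{-1}.
\]
Consequently,
\begin{equation}\label{eq:first}
\frac1{\#\Fc}\sum_{a\in\Fc}L(\half,\psi\chi_a)=\sum_\nn\frac{\psi(\nn)T(\nn)}{|\nn|^{1/2}}V\Big(\frac{|\nn|}A\Big)+O(P^{-1}).
\end{equation}
\end{para}

\begin{para}
Consider first the terms $\nn\notin\Ec$. Those with $|\nn|>AP=P^{k-\ell}$ contribute $O(P^{-1})$, by the rapid decay of $V$. We split the others into $O(\log P)$ dyadic ranges. By Proposition~\ref{prop:offdiag}, they contribute $O(1/\log P)$ in total.

It remains to treat the terms $\nn=\ei\in\Ec$. By \eqref{eq:Ecount}, we have
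\[
\sum_{\ei\in\Ec,\ |\ei|>P}|\ei|^{-1/2}\ll P^{-1/6}.
\]
Suppose that $|\ei|\le P$. If some $\pp_\pi$ with $\pi\in\Pc_i$ divided $\ei$, then $\pp_\pi^r$ would divide $\ei$, and we would have $|\ei|>(2^{-k}P)^r>P$. Thus $T(\ei)=1$, by \eqref{eq:chin}. Also $V(|\ei|/A)=1+O(P^{-1})$. The terms $\nn\in\Ec$ in \eqref{eq:first} therefore contribute
\[
\sum_{\ei\in\Ec}\frac{\psi(\ei)}{|\ei|^{1/2}}+O(P^{-1/6})=C_\psi+O(P^{-1/6}).
\]
Since $r\ge3$, the Euler product $C_\psi$ converges absolutely. None of its factors vanishes, so $C_\psi\ne0$. This proves Theorem~\ref{thm:C}. \qed
\end{para}

\section{Proof of the non-vanishing theorem}

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{para}
Let $0<\eps<1$. Choose the set $S$ in \S\ref{sec:data} so that it contains the prescribed finite places. Choose $k>3/\eps$ as in \eqref{eq:param}, and put $P=X^{1/k}$. For $a\in\Fc$, the character $\chi_a$ has exact order $r$ and satisfies $q(\chi_a)\le X$. By \S\ref{sec:chars}, it also has all the further properties listed in Theorem~\ref{thm:A}.

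Let $\Xc$ be the set of characters $\chi_\pi$ with $\pi\in\Pc_1\cup\dots\cup\Pc_k$. It satisfies the hypotheses of Theorem~\ref{thm:B} with $\nu=n$. Each tuple in $\Xc^k$ arises from at most $n^k$ elements of $\Fc$. Therefore
\[
\sum_{a\in\Fc}|L(\half,\psi\chi_a)|^2\ll P^{k+5/2}.
\]
On the other hand, Theorem~\ref{thm:C} gives
\[
\Big|\sum_{a\in\Fc}L(\half,\psi\chi_a)\Big|\gg\frac{P^k}{(\log P)^k}
\]
for large $P$. By the Cauchy--Schwarz inequality,
\[
\#\{a\in\Fc:L(\half,\psi\chi_a)\ne0\}\gg\frac{P^{k-5/2}}{(\log P)^{2k}}.
\]
The map $a\mapsto\chi_a$ is at most $n^k$-to-one on $\Fc$. Hence, for large $X$, there are at least $P^{k-3}=X^{1-3/k}\ge X^{1-\eps}$ distinct characters of the required kind with $L(\half,\psi\chi)\ne0$.
\end{para}

\begin{para}
For the upper bound, let $\chi$ have order dividing $r$ and conductor $\ff$. It is determined, up to a character of the narrow class group, by its restrictions to the local units at the primes dividing $\ff$. There are at most $r$ choices for this restriction at a prime not dividing $r$, and $O(1)$ choices at each prime dividing $r$. So there are $O(r^{\omega(\ff)})=O(|\ff|^{\eps/2})$ such characters, where $\omega(\ff)$ is the number of distinct prime divisors of $\ff$. Summing over $|\ff|\le X$ completes the proof. \qed
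\end{para}

\subsection{Proof of Corollary~\ref{cor:main}}
Part (a) is the case $F=\Q$, $\psi=1$ of Theorem~\ref{thm:A}.

For part (b), the cyclic cubic extensions $E/F$ correspond bijectively to the pairs $\{\chi,\ov\chi\}$ of Hecke characters of order $3$. The relative discriminant of $E/F$ is $\ff(\chi)^2$, and $\zeta_E(s)/\zeta_F(s)=L(s,\chi)L(s,\ov\chi)$. The value of this quotient at $s=\half$ is $|L(\half,\chi)|^2$. Now apply Theorem~\ref{thm:A} with $r=3$, $\psi=1$, and $X^{1/2}$ in place of $X$. \qed

\end{document}
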